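\documentclass[12pt]{amsart}
\usepackage{a4wide,amsthm,amsmath,amssymb}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Hole and overcrowding probabilities]{Hole and overcrowding probabilities for power series with non-Gaussian coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that a power series with independent, identically distributed coefficients has no zeros in the disc $|z|\le r$ is studied when $r\to1$. Its logarithmic asymptotics is found for every bounded coefficient law, in terms of the concentration function of the law. For random signs, the logarithm is asymptotic to $\frac{\log 2}{2}(1-r)^{-1}\log(1-r)$. Unbounded laws exhibit a transition at which the Gaussian law is the borderline case. The probability of having unusually many zeros is also determined for all subgaussian laws, in a range which for random signs extends to the largest possible number of zeros. The bounds from above are obtained by dividing the series by one of finitely many inner functions.
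\end{abstract}

\maketitle

\section{Introduction}

We consider the random power series
\[ f(z)=\sum_{j=0}^\infty \xi_j z^j, \]
where the $\xi_j$ are independent copies of a non-constant complex random variable $\xi$, and we let $n(r)$ be the number of zeros of $f$ in $|z|\le r$, counted with multiplicity. The hole problem asks how fast $\PP(n(r)=0)$ decays when $r\to1$. For complex Gaussian $\xi$, Peres and Vir\'ag \cite{PV} proved that $n(r)$ is distributed as a sum of independent Bernoulli variables with means $r^2,r^4,\ldots$, whence
\begin{equation}\label{PV} \log\PP(n(r)=0)\sim-\frac{\pi^2}{12(1-r)}. \end{equation}
Their proof depends on the determinantal structure of the Gaussian zero set. Our purpose is to solve the problem for other laws, the basic example being that of random signs.

The answer involves the concentration function of $\xi$ and two functions derived from it:
\[ Q(\delta):=\sup_{a\in\C}\PP(|\xi-a|\le\delta),\qquad q(t):=\log\frac1{Q(e^{-t})},\qquad I(T):=\int_0^Tq(t)\,dt. \]
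We will say that $\xi$ is \emph{symmetric with tail exponent} $\alpha$ if $\log\PP(|\xi|>x)=-x^{\alpha+o(1)}$ when $x\to\infty$ and the law of $\xi$ is either real and symmetric or rotation invariant.

\begin{theorem}\label{hole}
The following holds when $r\to1$.
\begin{itemize}
\item[(a)] If $\xi$ is bounded, then
\[ \log\PP(n(r)=0)=-\frac1{1-r}\,I\Big(\Big(\frac12+o(1)\Big)\log\frac1{1-r}\Big). \]
\item[(b)] If $\xi$ is symmetric with tail exponent $\alpha$, $2<\alpha<\infty$, then
\[ \log\PP(n(r)=0)=-\frac1{1-r}\,I\Big(\Big(\frac12-\frac1\alpha+o(1)\Big)\log\frac1{1-r}\Big). \]
\item[(c)] If $\xi$ is symmetric with tail exponent $\alpha$, $0<\alpha\le2$, then
\[ \log\PP(n(r)=0)=-(1-r)^{-\alpha/2+o(1)}. \]
\end{itemize}
\end{theorem}

Part (a) needs no symmetry, centering, or regularity of the law. In part (c) we obtain only the exponent. The factor $1/2-1/\alpha$ in part (b) vanishes at the Gaussian exponent $\alpha=2$, which accounts for the absence of a logarithm in \eqref{PV}.

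By inserting the asymptotics of $I$ into part (a), we get the following.

\begin{corollary}\label{cor}
Suppose that $\xi$ is bounded.
\begin{itemize}
\item[(a)] If $\xi$ has atoms and $p$ is the largest mass of an atom, then
\[ \log\PP(n(r)=0)\sim-\frac{\log(1/p)}{2(1-r)}\log\frac1{1-r}. \]
\item[(b)] If $Q(\delta)=\delta^{d+o(1)}$ when $\delta\to0$, for some $d>0$, then
\[ \log\PP(n(r)=0)\sim-\frac{d}{8(1-r)}\log^2\frac1{1-r}. \]
\end{itemize}
\end{corollary}

Here $p=1/2$ for Rademacher coefficients (independent uniform signs), $d=1$ for Steinhaus coefficients, and $d=2$ for coefficients uniformly distributed in a disc. Thus even the order of magnitude of $\log\PP(n(r)=0)$ depends on the law. Real zeros behave differently: Dembo, Poonen, Shao, and Zeitouni \cite{DPSZ} showed that the probability that a random polynomial has no real zeros decays with the same exponent for all centered laws with finite moments.

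Hole probabilities have mostly been studied for Gaussian series. The order of decay for the Gaussian entire function was found by Sodin and Tsirelson \cite{ST}, and the constant by Nishry \cite{Ni}. Buckley, Nishry, Peled, and Sodin \cite{BNPS} treated the hyperbolic Gaussian series in the disc, for which \eqref{PV} is a critical case, and Krishnapur \cite{Kr} studied overcrowding. Outside the Gaussian setting, Butez and Zeitouni \cite{BZ} proved a large deviation principle for the empirical distribution of the zeros of random polynomials whose coefficients have densities. For random signs, the main general tool has been the log-integrability theorem of Nazarov, Nishry, and Sodin \cite{NNS}, which gives an upper bound of the form $\exp(-c|\log(1-r)|^{1/6})$ for the hole probability. We know of no earlier determination of the order of $\log\PP(n(r)=0)$ for any bounded law.

The function $I$ also governs overcrowding. We call $\xi$ \emph{subgaussian} if $\E e^{c|\xi|^2}<\infty$ for some $c>0$.

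\begin{theorem}\label{over}
Suppose that $\xi$ is subgaussian and that $\gamma<1/2$. If $r\to1$, $k(1-r)\to\infty$, and $k(1-r)\le\gamma\log\frac1{1-r}$, then
\[ \log\PP(n(r)\ge k)=-\frac1{1-r}\,I\big((1+o(1))k(1-r)\big). \]
\end{theorem}

For complex Gaussian coefficients the right-hand side is asymptotic to $-k^2(1-r)$, in agreement with \cite{PV}. For random signs we get $\PP(n(r)\ge k)=2^{-(1+o(1))k}$. In the latter case, the number $1/2$ cannot be increased, because Jensen's formula gives $(1-r)n(r)\le(1/2+o(1))\log\frac1{1-r}$ for every choice of signs.

Our third theorem shows how the hole probability changes if some zeros are allowed.

\begin{theorem}\label{few}
Suppose that $\xi$ is a uniform random sign and that $\gamma<1$. Then, uniformly for integers $0\le k\le(1-r)^{-\gamma}$,
\[ \log\PP(n(r)\le k)\sim-\frac{\log2}{2(1-r)}\log\frac1{(k+1)(1-r)}. \]
\end{theorem}

We do not treat the range $k\asymp1/(1-r)$, which contains the typical values of $n(r)$.

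Each of the events above forces either a very large coefficient or an abnormally small geometric mean of $|f|$ on $|z|=r$. In the second case, we show that $f$ is nearly divisible by a member of a fixed, fairly small family of inner functions. The reciprocal of this inner function then predicts each coefficient of $f$ from the preceding ones with a small error, and the probability that all these predictions succeed is controlled by $Q$. The principle that accurate linear prediction makes a finitely valued sequence rigid goes back to Szeg\H{o} \cite{Sz}; see Borichev, Sodin, and Weiss \cite{BSW} for its use for stationary processes. What we add is a way of choosing the predictor from a family small enough for a union bound to be sharp.

For the bounds from below, the standard device is to make many coefficients small \cite{ST,Ni}. This is impossible for random signs, and we make the coefficients nearly constant on long blocks instead. Theorem~\ref{few} also uses the flat Littlewood polynomials of \cite{BBMST}.

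Section~3 contains the general method. It is applied in Section~4 to the logarithmic integral of $f$. The bounds from above and from below in our three theorems are proved in Sections~5 and~6, respectively.

\section{Preliminaries}

Throughout the paper, we write
\[ r=e^{-h},\qquad 0<h\le1,\qquad \Lambda:=\log(1/h),\qquad f_r(z):=f(rz), \]
so that $h\sim1-r$ when $r\to1$. We let $\sigma$ be normalized Lebesgue measure on the unit circle $\T$ and $\|\cdot\|$ the norm of $H^2$. Positive constants $c$, $C$, $T_0$ may depend on the law of $\xi$ and on fixed parameters such as $\eps$, but never on $h$, $T$, or $k$.

\subsection{The function $I$}
The function $q$ is nonnegative and nondecreasing. Since a fixed disc can be covered by $Ce^{2t}$ discs of radius $e^{-t}$, we have
\begin{equation}\label{Qlow} Q(e^{-t})\ge ce^{-2t},\qquad t\ge0. \end{equation}
If $\PP(|\xi-a_n|\le\delta_n)\ge p'>0$ and $\delta_n\to0$, then $(a_n)$ is bounded, and each of its limit points is an atom of mass at least $p'$. Hence $q(t)\to\log(1/p)\in(0,\infty]$ when $t\to\infty$, where $p$ is the largest mass of a point.

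It follows that $I$ is convex, that $I(\lambda T)\ge\lambda I(T)$ for $\lambda\ge1$, and that $cT\le I(T)\le CT^2$ for large $T$. Consequently, for fixed $0<\eps<1$ and $T\to\infty$,
\begin{equation}\label{absorb} I((1-\eps)T)\le(1+o(1))I(T+o(T))+o(T)\le I((1+\eps)T). \end{equation}
We will use \eqref{absorb} freely to absorb errors, and in particular to pass between $1/h$ and $1/(1-r)$.

\subsection{Jensen's formula}
Set
\[ L(r):=\int_\T\log|f_r|\,d\sigma. \]
Then $\log|\xi_0|\le L(r)\le\log\|f_r\|$, with equality on the left if $n(r)=0$. For $0<r_1<r_2<1$, Jensen's formula gives
\begin{equation}\label{jensen} n(r_1)\log\frac{r_2}{r_1}\le L(r_2)-L(r_1)\le n(r_2)\log\frac{r_2}{r_1}. \end{equation}

\subsection{The size of a random series}
We need two standard estimates.

\begin{lemma}\label{norm}
\begin{itemize}
\item[(a)] If $\xi$ is subgaussian and $T\ge T_0$, then
\[ \PP(\|f_r\|>T^2h^{-1/2})\le e^{-T^3/h}. \]
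\item[(b)] If $\E|\xi|^2\exp(|\xi|^\beta)<\infty$ for some $0<\beta<2$, then
\[ \PP(\|f_r\|>Ch^{-1/2})\le Ch^{-1}\exp(-h^{-\beta/2}). \]
\end{itemize}
\end{lemma}

\begin{proof}
By H\"older's inequality,
\[ \E e^{c\|f_r\|^2}\le\prod_j\big(\E e^{c|\xi|^2}\big)^{e^{-2hj}}\le e^{C/h}, \]
and part (a) follows from Markov's inequality.

For part (b), set $Y_j:=\min(|\xi_j|^2e^{-2hj},1/h)$. The probability that $Y_j\ne|\xi_j|^2e^{-2hj}$ for some $j$ is at most
\[ C\sum_j\exp(-h^{-\beta/2}e^{\beta hj})\le Ch^{-1}\exp(-h^{-\beta/2}). \]
With $\lambda:=h^{1-\beta/2}$ we have $\lambda Y_j\le|\xi_j|^\beta$, and so
\[ \E e^{\lambda Y_j}\le1+\lambda\E Y_je^{\lambda Y_j}\le1+C\lambda e^{-2hj}. \]
Hence $\PP(\sum_jY_j>C/h)\le e^{-\lambda/h}$ for large $C$, and $\lambda/h=h^{-\beta/2}$.
\end{proof}

We say that a centered variable $X$ has \emph{scale} $s$ if $\E e^{\Real(\lambda X)}\le e^{s^2|\lambda|^2}$ for all complex $\lambda$. This holds if $|X|\le s$, and it holds for some $s$ if $X$ is subgaussian. It implies that $\E|X|^2\le Cs^2$. The next lemma is a form of the Salem--Zygmund inequality \cite{SZ}.

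\begin{lemma}\label{sup}
Let $N(z)=\sum_jX_jz^j$, where the $X_j$ are independent and centered and have scales $s_j$. Set $V^2:=\sum_js_j^2r^{2j}$ and $U:=\sum_jjs_jr^{j-1}$. If $h\le1/2$, then with probability at least $1/2$,
\[ \max_{|z|\le r}|N(z)|\le C\big(V\sqrt\Lambda+h^3U\big). \]
\end{lemma}

\begin{proof}
If $|z|=r$, then $N(z)$ has scale $V$, whence $\PP(|N(z)|>x)\le4e^{-x^2/(8V^2)}$. We apply this with $x=CV\sqrt\Lambda$ at $\lceil h^{-3}\rceil$ equally spaced points of the circle. Between these points we use that $\E\max_{|z|=r}|N'(z)|\le CU$, along with Markov's inequality. The maximum principle finishes the proof.
\end{proof}

Note that $h^3U\le Ch$ if the scales $s_j$ are bounded by a constant.

\section{The general method}

\subsection{A finite family of inner functions}
The following lemma is deterministic. Its main feature is that the size of the family is only polynomial in $T$ for fixed $m$, while $1/S(0)$ is exponential in $T$.

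\begin{lemma}\label{net}
Let $0<\rho<1$, $0<\eta<1$, $T\ge2$, and $m:=\lceil2\pi/(\eta(1-\rho))\rceil$. There is a family $\mathcal S$ of at most $(e(T+1))^m$ singular inner functions, each satisfying
\[ 0<S(0)\le e^{-(1-\eta)(T-1)}, \]
with the following property. If $\|F\|\le1$ and $\int_\T\log|F|\,d\sigma\le-T$, then for some $S$ in $\mathcal S$,
\[ \int_\T\Big|\frac{F(\rho\zeta)}{S(\rho\zeta)}\Big|^2d\sigma(\zeta)\le2. \]
\end{lemma}

\begin{proof}
Divide $\T$ into $m$ equal arcs $A_l$ with midpoints $\zeta_l$. We let $\mathcal S$ consist of the functions
\[ S(z)=\exp\Big(-\frac{1-\eta}m\sum_{l=1}^mn_l\frac{\zeta_l+z}{\zeta_l-z}\Big), \]
where the $n_l$ are nonnegative integers with sum $n:=\lceil m(T-1)\rceil$. The bound for $S(0)$ is clear. Since $n\le mT$, the number of these functions is at most $\binom{n+m}{m}\le(e(T+1))^m$.

We may assume that $F\not\equiv0$. Write $\log|F|=\psi^+-\psi^-$ on $\T$, where $\psi^\pm$ are the positive and negative parts. Then $\int\psi^-d\sigma\ge T$. We can therefore choose integers $n_l$ with sum $n$ such that
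\[ 0\le n_l\le m\int_{A_l}\psi^-d\sigma. \]
Let $S$ be the corresponding member of $\mathcal S$.

Let $P_z(\zeta)=(1-|z|^2)/|\zeta-z|^2$, and denote the Poisson integral by $P[\cdot]$. If $|z|=\rho$ and $\zeta$ is in $A_l$, then
\[ |\zeta-z|\le|\zeta_l-z|+\pi/m\le(1+\eta/2)|\zeta_l-z|, \]
so that $P_z(\zeta)\ge(1-\eta)P_z(\zeta_l)$. Hence $-\log|S(z)|\le P[\psi^-](z)$ for $|z|=\rho$. We combine this with the inequality $\log|F(z)|\le P[\log|F|](z)$, valid for $F$ in $H^2$ \cite[Chapter II]{Ga}, and with the convexity of the exponential function. This gives
\[ |F(z)/S(z)|^2\le\exp\big(2P[\psi^+](z)\big)\le P\big[\max(1,|F|^2)\big](z),\qquad|z|=\rho. \]
The mean of the right-hand side over $|z|=\rho$ is at most $1+\|F\|^2\le2$.
\end{proof}

\subsection{A general theorem}
We now turn Lemma~\ref{net} into a probability estimate. We allow a deterministic initial part of the series, because the estimate will also be needed conditionally.

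\begin{theorem}\label{general}
Fix $0<\eps<1/4$ and $A\ge1$. Suppose that $T\ge T_0$, $0\le j_0\le AT/h$, and $w\ge\sqrt h\,e^{-\eps T}$. Let $R$ and $D$ be nonrandom polynomials with $D(0)=1$, and set
\[ F(z):=R(z)+wD(z)\sum_{j\ge j_0}e^{-h(j-j_0)}\xi_jz^j. \]
Then
\[ \PP\Big(\|F\|\le1,\ \int_\T\log|F|\,d\sigma\le-T\Big)\le\exp\Big(-\frac1hI((1-3\eps)T)\Big). \]
Here $T_0$ depends only on $\eps$, $A$, and the law of $\xi$.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{net} with $\eta:=\eps/(2A+4)$ and $\rho:=e^{-\eta h}$. Then $m\le14/(\eta^2h)$, so that
\begin{equation}\label{count} \log\#\mathcal S\le Ch^{-1}\log T. \end{equation}
For a fixed $S$ in $\mathcal S$, write $S(0)F(z)/S(z)=\sum_jc_jz^j$. The function $S(0)D/S$ takes the value $1$ at the origin. Therefore
\[ c_{j_0+i}=we^{-hi}(\xi_{j_0+i}-a_i),\qquad i\ge0, \]
where $a_i$ is a function of $\xi_{j_0},\ldots,\xi_{j_0+i-1}$ that depends on $S$.

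If the event in the theorem occurs, then for some $S$ in $\mathcal S$,
\[ \sum_j|c_j|^2\rho^{2j}\le2e^{-2(1-\eta)(T-1)}. \]
We keep only the terms with $j=j_0+i$ and $0\le i<J:=\lceil T/h\rceil$. For these, $\rho^j\ge e^{-\eta(A+1)T}$. Our choice of $\eta$ and the lower bound for $w$ then give
\[ he^{-2\eps T}\sum_{i<J}e^{-2hi}|\xi_{j_0+i}-a_i|^2\le2e^2e^{-2T+\eps T}\le e^{-2T+2\eps T} \]
for large $T$. In other words,
\begin{equation}\label{predict} \sum_{i<J}\frac{|\xi_{j_0+i}-a_i|^2}{\delta_i^2}\le\frac1h,\qquad\delta_i:=e^{-(1-2\eps)T+hi}. \end{equation}

It remains to estimate the probability of \eqref{predict} for a fixed $S$. For every complex number $a$ and large $T$, we infer from \eqref{Qlow} that
\[ \E\exp(-|\xi-a|^2/\delta_i^2)\le Q(T\delta_i)+e^{-T^2}\le(1+1/T)Q(T\delta_i). \]
We use Markov's inequality and integrate out the variables $\xi_{j_0+i}$ one at a time, starting with the last one. Since $J\le2T/h$, this shows that \eqref{predict} has probability at most
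\[ e^{1/h}(1+1/T)^J\prod_{i<J}Q(T\delta_i)\le\exp\Big(\frac3h-\sum_{i<J}q(\tau-hi)\Big), \]
where $\tau:=(1-2\eps)T-\log T$. As $q$ is nonnegative and nondecreasing and $hJ\ge\tau$, the last sum is at least $I(\tau)/h$. We sum over $S$ and use \eqref{count} and \eqref{absorb}.
\end{proof}

\subsection{A generic choice of coefficients for the bounds from below}
The estimate \eqref{predict} suggests that the $j$th coefficient should be confined to a disc of radius about $e^{-T+hj}$. We keep the discs fixed on long blocks, so that multiplication by $1-z$ removes almost all of the mean.

\begin{lemma}\label{blocks}
Suppose that $\xi$ is subgaussian. Fix $\eps=1/K$, where $K$ is a positive integer, let $T\ge T_0$, and set $\ell:=\lceil\eps T/h\rceil$. There is an event $\mathcal A=\mathcal A(h,T)$, which confines each of $\xi_0,\ldots,\xi_{K\ell-1}$ to a prescribed disc, such that
\begin{equation}\label{cost} \PP(\mathcal A)\ge\exp\big(-I((1+2\eps)T)/h\big). \end{equation}
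Conditionally on $\mathcal A$, we have $f=M+N$, where
\begin{equation}\label{mean} M(z)=\frac1{1-z}\Big(b_0+\sum_{i=1}^K(b_i-b_{i-1})z^{i\ell}\Big),\qquad|b_i|\le C\sqrt T, \end{equation}
is nonrandom, and $N$ has independent centered coefficients whose scales $s_j\le C$ satisfy
\begin{equation}\label{noise} \sum_js_j^2e^{-2h'j}\le\frac C{h'}e^{-2Th'/h},\qquad0<h'\le h. \end{equation}
\end{lemma}

\begin{proof}
Set $\delta_i:=e^{-(1-i\eps)T}$ for $0\le i\le K$. For $i<K$, choose a closed disc $D_i$ of radius $\delta_i$ with $\PP(\xi\in D_i)=Q(\delta_i)$; the supremum defining $Q$ is attained by upper semicontinuity. Let $\mathcal A$ be the event that $\xi_j$ is in $D_i$ whenever $i\ell\le j<(i+1)\ell$ and $i<K$. Then
\[ -\log\PP(\mathcal A)=\ell\sum_{i<K}q((1-i\eps)T)\le\frac\ell{\eps T}I((1+\eps)T), \]
which gives \eqref{cost} by \eqref{absorb}.

The coefficients remain independent under the conditioning. Set $b_i:=\E(\xi\mid\xi\in D_i)$ for $i<K$ and $b_K:=\E\xi$, and let $M$ be the conditional mean of $f$. This gives the formula in \eqref{mean}. By \eqref{Qlow} and subgaussianity, each $D_i$ meets the disc $|z|\le C\sqrt T$, which gives the bound for $b_i$.

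The coefficients of $N=f-M$ have scale $C\delta_i$ on the $i$th block, where the $K$th block consists of all $j\ge K\ell$. Since $\delta_ie^{-h'i\ell}\le e^{-Th'/h}$ for $0\le i\le K$, we obtain \eqref{noise} by summing $K+1$ geometric series.
\end{proof}

It follows from \eqref{mean} and \eqref{noise} that, with $r'=e^{-h'}$ and $0<h'\le h$,
\begin{equation}\label{second} \E\big(\|(1-r'z)f_{r'}\|^2\mid\mathcal A\big)\le C\big(T+e^{-2Th'/h}/h'\big). \end{equation}
The factor $1-r'z$ does not affect the logarithmic integral, so that
\begin{equation}\label{factor} L(r')=\int_\T\log|(1-r'z)f_{r'}|\,d\sigma\le\log\|(1-r'z)f_{r'}\|. \end{equation}

\section{General bounds for the logarithmic integral}

The quantity $\frac12\Lambda$ is the natural level for $L(r)$, since $\E\|f_r\|^2\asymp1/h$. The next theorem gives the cost of going $T$ units below it.

\begin{theorem}\label{logint}
Suppose that $\xi$ is subgaussian, and fix $0<\eps<1$.
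\begin{itemize}
\item[(a)] If $T\ge T_0$, then
\[ \PP\big(L(r)\le\tfrac12\Lambda-T\big)\le\exp\big(-I((1-\eps)T)/h\big). \]
\item[(b)] If $\gamma<1/2$ is fixed and $T_0\le T\le\gamma\Lambda$, then
\[ \PP\big(L(r)\le\tfrac12\Lambda-T\big)\ge\exp\big(-I((1+\eps)T)/h\big). \]
\end{itemize}
\end{theorem}

\begin{proof}
For part (a), set $F:=\sqrt h\,T^{-2}f_r$. By part (a) of Lemma~\ref{norm}, we have $\|F\|\le1$ outside an event of probability $e^{-T^3/h}$. If $L(r)\le\frac12\Lambda-T$, then $\int\log|F|\,d\sigma\le-T$. We apply Theorem~\ref{general} with $R=0$, $D=1$, $j_0=0$, and $\eps/5$ in place of $\eps$, and we conclude by \eqref{absorb}.

For part (b), choose $\eps'=1/K$ much smaller than $\eps$ and so small that $(1+\eps')\gamma<1/2$. Set $T':=(1+\eps')T$, and condition on the event $\mathcal A(h,T')$ of Lemma~\ref{blocks}, formed with $\eps'$. The right-hand side of \eqref{second}, with $h'=h$, is then at most $Ce^{-2T'}/h$. By \eqref{factor} and Markov's inequality,
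\[ L(r)\le\tfrac12\Lambda-T'+C\le\tfrac12\Lambda-T \]
with conditional probability at least $1/2$. The result follows from \eqref{cost}.
\end{proof}

\section{Proofs of the bounds from above}

In this section and the next, $\eps>0$ is a small fixed number, which we let tend to $0$ at the end of each proof.

\begin{proof}[Proof of the bound from above in Theorem~\ref{hole}]
If $n(r)=0$, then $L(r)=\log|\xi_0|$. In part (a), it is therefore enough to apply part (a) of Theorem~\ref{logint} with $T=\frac12\Lambda-C$.

In part (b), the variable $\xi$ is subgaussian. For small $h$, the event $|\xi_0|>h^{-1/\alpha-\eps}$ has probability at most $\exp(-h^{-1-\eps})$, which is negligible because $I(\Lambda)\le C\Lambda^2$. On the complementary event, we apply part (a) of Theorem~\ref{logint} with $T=(1/2-1/\alpha-\eps)\Lambda$.

In part (c), fix $0<\beta<\alpha$ and set $F:=\sqrt h\,f_r/C$, where $C\ge1$ is the constant in part (b) of Lemma~\ref{norm}. If $n(r)=0$, then one of the following three events occurs:
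\[ |\xi_0|>h^{-1/2+\eps};\qquad\|F\|>1;\qquad\|F\|\le1\ \text{ and }\int_\T\log|F|\,d\sigma\le-\eps\Lambda. \]
The first has probability $\exp(-h^{-\alpha/2+\alpha\eps+o(1)})$, and the second has probability at most $Ch^{-1}\exp(-h^{-\beta/2})$. By Theorem~\ref{general}, the third has probability at most $e^{-1/h}$ for small $h$. We finally let $\beta\to\alpha$.
\end{proof}

\begin{proof}[Proof of the bound from above in Theorem~\ref{over}]
Set $\tau:=kh$ and $r_2:=e^{-\eps h}$. By part (a) of Lemma~\ref{norm},
\[ L(r_2)\le\log\|f_{r_2}\|\le\tfrac12\Lambda+2\log\tau+C \]
outside an event of probability at most $e^{-\tau^3/h}$, which is negligible. If also $n(r)\ge k$, then the left inequality in \eqref{jensen} gives
\[ L(r)\le L(r_2)-(1-\eps)\tau\le\tfrac12\Lambda-(1-2\eps)\tau \]
for large $\tau$. We conclude by part (a) of Theorem~\ref{logint}.
\end{proof}

\begin{proof}[Proof of the bound from above in Theorem~\ref{few}]
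Set $h_1:=1/(k+1)$ and $r_1:=e^{-h_1}$, so that $h\le h_1\le1$ when $h$ is small. If $n(r)\le k$, then the right inequality in \eqref{jensen} gives
\[ L(r)\le\log\|f_{r_1}\|+k(h_1-h)\le\tfrac12\log(k+1)+C. \]
We apply part (a) of Theorem~\ref{logint} with $T=\frac12\log\frac1{(k+1)h}-C$, noting that $I(T)=T\log2$ for random signs.
\end{proof}

\section{Proofs of the bounds from below}

We now assume that $1/\eps=K$ is an integer.

\subsection{The hole probability}
In parts (a) and (b) of Theorem~\ref{hole}, we set respectively $\theta:=0$ and $\theta:=1/\alpha$, and we let
\[ T:=(1/2-\theta+2\eps)\Lambda. \]
The function $M$ in \eqref{mean} may vanish in the disc if $b_0$ is very small. The next lemma removes this difficulty at a negligible cost.

\begin{lemma}\label{comb}
For small $h$, we can modify the event $\mathcal A(h,T)$, losing at most a factor $e^{-C/h}$ in \eqref{cost}, so that the properties of $N$ in Lemma~\ref{blocks} are preserved and
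\begin{equation}\label{shape} M(z)=(1+o(1))\frac{b}{1-z^\nu} \end{equation}
uniformly for $|z|\le r$ when $h\to0$. Here $\nu$ is a positive integer, $b=M(0)$, and $T^{-3}\le|b|\le C\sqrt T$.
\end{lemma}

\begin{proof}
We have $|z|^\ell\le e^{-\eps T}$ for $|z|\le r$. If $|b_0|\ge T^{-3}$, then \eqref{mean} gives \eqref{shape} with $\nu=1$ and $b=b_0$, and no modification is needed.

Suppose that $|b_0|<T^{-3}$. Fix a compact set $E$ with $0\notin E$ and $\PP(\xi\in E)>0$. Some disc $D_*$ of radius $e^{-T}$ meets $E$ and satisfies $\PP(\xi\in D_*)\ge ce^{-2T}$. Set
\[ b:=\E(\xi\mid\xi\in D_*),\qquad\nu:=\lceil T^2\rceil,\qquad\nu':=\lceil\ell/\nu\rceil. \]
Then $c\le|b|\le C$. For the $\nu'$ multiples $j$ of $\nu$ in $[0,\ell)$, we replace the condition $\xi_j\in D_0$ by $\xi_j\in D_*$. This leaves the scales $s_j$ unchanged and costs at most a factor $(ce^{-2T})^{\nu'}\ge e^{-C/h}$. The new conditional mean is
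\[ M(z)=(b-b_0)\frac{1-z^{\nu\nu'}}{1-z^\nu}+\frac{O(T^{-3})}{1-z}. \]
Since $\nu\nu'\ge\ell$ and $|1-z^\nu|\le\nu|1-z|$, we again obtain \eqref{shape}.
\end{proof}

\begin{proof}[Proof of the bound from below in Theorem~\ref{hole}]
We begin with parts (a) and (b), and we condition on the event of Lemma~\ref{comb}. By \eqref{noise} and Lemma~\ref{sup}, with conditional probability at least $1/2$,
\begin{equation}\label{small} \max_{|z|\le r}|N(z)|\le C\big(h^{-\theta+2\eps}\sqrt\Lambda+h\big)=o(h^{-\theta+\eps}). \end{equation}

In part (a), the right-hand side of \eqref{small} is $o(h^\eps)$, while $|M(z)|\ge T^{-3}/3$ for $|z|\le r$ by \eqref{shape}. Hence $f=M+N$ has no zeros in $|z|\le r$. The desired bound follows from \eqref{cost} and \eqref{absorb}.

In part (b), we take $\eps<\theta$ and replace the condition on $\xi_0$ by
\[ |\xi_0|>X:=h^{-\theta+\eps},\qquad|\arg(\xi_0/b)|\le\pi/4. \]
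Note that $b$ is real if $\xi$ is real. By our assumptions on the law, the new condition has probability at least $\frac14\PP(|\xi|>X)\ge e^{-1/h}$ for small $h$. We now have $f=u+M+N$, where $u:=\xi_0-b$ and the constant term of $N$ has been deleted. The estimate \eqref{small} still holds with conditional probability at least $1/2$.

For small $h$, we have $|u|\ge X/2$ and $|\arg(u/b)|\le\pi/3$. The function $W(z):=b/(1-z^\nu)$ satisfies $|\arg(W/b)|<\pi/2$. Thus the angle between $u$ and $W$ is at most $5\pi/6$, and
\[ |u+W|\ge\tfrac12\max(|u|,|W|). \]
Since $M-W=o(|W|)$ and $N=o(X)$, the function $f$ has no zeros in $|z|\le r$. We conclude as in part (a).

In part (c), we may multiply the $\xi_j$ by independent random signs without changing their law. We apply Lemma~\ref{sup} to $f-\xi_0$, conditionally on the original variables, with $s_j=|\xi_j|$. Since $\E V^2\le C/h$ and $\E U\le C/h^2$, we get
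\[ \max_{|z|\le r}|f(z)-\xi_0|\le Ch^{-1/2}\sqrt\Lambda \]
with probability at least $1/4$. This event is independent of $\xi_0$. Therefore, for small $h$,
\[ \PP(n(r)=0)\ge\tfrac14\PP(|\xi_0|>h^{-1/2-\eps})=\exp(-h^{-\alpha/2-\alpha\eps+o(1)}). \qedhere \]
\end{proof}

\subsection{Many zeros}
Here we use both halves of the general method. Lemma~\ref{blocks} makes the logarithmic integral small on an inner circle, and Theorem~\ref{general} prevents it from being too small on the circle $|z|=r$.

\begin{proof}[Proof of the bound from below in Theorem~\ref{over}]
Choose $\eps$ so small that $(1+\eps)^2\gamma<1/2$, and set
\[ \tau:=kh,\qquad h_1:=(1+\eps)h,\qquad r_1:=e^{-h_1},\qquad T:=(1+\eps)^2\tau. \]
We condition on the event $\mathcal A(h_1,T)$. It involves only the coefficients with indices below $j_0:=K\lceil\eps T/h_1\rceil$, and $j_0\le(1+\eps)k+K$.

We apply \eqref{second} with $h_1$ in place of $h$, first for $h'=h_1$ and then for $h'=h$. The term $T$ in \eqref{second} is negligible because $T\le\gamma'\Lambda$ for some $\gamma'<1/2$. Hence there is a constant $C_1$ such that, with conditional probability at least $1/2$,
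\begin{equation}\label{two}
\begin{aligned}
\|(1-r_1z)f_{r_1}\|&\le C_1h^{-1/2}e^{-T},\\
\|(1-rz)f_r\|&\le\lambda:=C_1h^{-1/2}e^{-(1+\eps)\tau}.
\end{aligned}
\end{equation}

For fixed values of $\xi_0,\ldots,\xi_{j_0-1}$, the function $F:=\lambda^{-1}(1-rz)f_r$ has the form considered in Theorem~\ref{general}, with $D(z)=1-rz$ and $w=e^{-hj_0}/\lambda\ge c\sqrt h$. We apply that theorem with $\eps^2\tau/2$ in place of $T$, with $A=6/\eps^2$, and with $1/5$ in place of $\eps$. It shows that the event
\[ \|F\|\le1,\qquad\int_\T\log|F|\,d\sigma\le-\eps^2\tau/2 \]
has probability tending to $0$, uniformly in the fixed values. Thus, with conditional probability at least $1/4$, both \eqref{two} and the inequality $L(r)\ge\log\lambda-\eps^2\tau/2$ hold. By \eqref{factor} and \eqref{jensen}, we then have
\[ \eps h\,n(r)\ge L(r)-L(r_1)\ge T-(1+\eps)\tau-\eps^2\tau/2\ge\eps\tau, \]
that is, $n(r)\ge k$. In view of \eqref{cost}, we have shown that
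\[ \PP(n(r)\ge k)\ge\tfrac14\exp\big(-I((1+2\eps)(1+\eps)^2\tau)/h\big). \qedhere \]
\end{proof}

\subsection{Few zeros}
We will use the theorem of Balister, Bollob\'as, Morris, Sahasrabudhe, and Tiba \cite{BBMST}: there are absolute constants $c_0,C_0>0$ such that for every $d\ge2$ some polynomial $P$ of degree $d$ with coefficients $\pm1$ satisfies
\[ c_0\sqrt d\le|P(z)|\le C_0\sqrt d,\qquad z\in\T. \]

\begin{proof}[Proof of the bound from below in Theorem~\ref{few}]
If $k\ge2$, let $P$ be such a polynomial of degree $d=k$. If $k\le1$, let $P=1$ and $d=0$. Since $kh\to0$, Bernstein's inequality shows that $|P(z)|\ge c\sqrt{k+1}$ for $|z|=r$ when $h$ is small.

Set $T:=\frac12\log\frac1{(k+1)h}$, so that $T\ge c\Lambda$. Let $J$ be the least multiple of $d+1$ with $J\ge(1+\eps)T/h$. Then $J\sim(1+\eps)T/h$. The polynomial
\[ M(z):=P(z)\frac{1-z^J}{1-z^{d+1}} \]
has degree $J-1$ and coefficients $\pm1$. It has at most $k$ zeros in $|z|\le r$, and $|M(z)|\ge c\sqrt{k+1}$ for $|z|=r$.

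With probability $2^{-J}$, the first $J$ coefficients of $f$ are those of $M$. Given this, Lemma~\ref{sup} shows that with probability at least $1/2$,
\[ \max_{|z|\le r}|f(z)-M(z)|\le C\big(\sqrt{k+1}\,e^{-\eps T}\sqrt\Lambda+h\big)=o\big(\sqrt{k+1}\big). \]
In that case $n(r)\le k$ by Rouch\'e's theorem. Hence $\PP(n(r)\le k)\ge2^{-J-1}$, which is the desired estimate.
\end{proof}

\end{document}
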